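\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\tX}{\widetilde X}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\Poi}{Poi}

\title{The low-frequency spectrum of mean-field jammed networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

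\begin{document}

\begin{abstract}
Fix $d\ge2$, and put on each edge of a random $2d$-regular graph a unit spring with an independent uniform direction in $\R^d$. This is Parisi's mean-field model of a sphere packing at the jamming point. We prove his prediction that the limiting vibrational density of states has a finite positive limit at zero frequency. This rules out the logarithmic divergence suggested by later simulations. We also show that the low-frequency spectrum of the limiting tree is purely absolutely continuous, and that at mean degree $2d+\delta$ the plateau starts at a frequency proportional to $|\delta|$, with an explicit scaling function.

The results extend to fluctuating degrees that are at least $d+2$. Particles with $d+1$ contacts destroy the plateau, and we compute the exponent of the resulting divergence. The proofs rest on the non-degeneracy of a cavity message on Galton--Watson trees.
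\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section{Introduction}

\subsection{Context and main results}

Let $d\ge2$ and let $G_n$ be a random graph on $n$ vertices. Each edge $e$ carries an independent uniform unit vector $v_e\in\R^d$. The \emph{Hessian} of this network is the $dn\times dn$ matrix defined by
\begin{equation}\label{eq:hessian}
 \langle u,M_nu\rangle=\sum_{e=\{x,y\}}|v_e\cdot(u_x-u_y)|^2,\qquad u\in(\R^d)^n .
\end{equation}
The vertices represent particles, the edges contacts, and $u$ a small displacement. The \emph{frequencies} $\omega_j$ are the square roots of the eigenvalues of $M_n$, and we set $\nu_{G_n}=\frac1{dn}\sum_j\delta_{\omega_j}$.

Let $p$ be a degree distribution with mean $z$. Throughout, $N_o$ has law $p$, and $N$ has the law $\Prob(N=k-1)=kp_k/z$. We assume that $G_n$ converges locally in probability to the unimodular Galton--Watson tree with degree law $p$, and that its average degree tends to $z$ in probability. Random regular graphs and configuration models are the standard examples. Then $\nu_{G_n}$ converges weakly in probability to a deterministic measure $\nu_p$ (Lemma~\ref{lem:limit}). Its density $D(\omega)$, where it exists, is the \emph{density of states}.

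When $z=2d$ there are as many springs as degrees of freedom. Packings of soft spheres are in this situation at the jamming point. Simulations show that their density of states then stays flat down to zero frequency, in contrast with Debye's law $\omega^{d-1}$ for crystals. When $z=2d+\delta$, this plateau starts at a frequency $\omega^*\propto\delta$ \cite{OSLN,SLN,WNW}.

Parisi \cite{Parisi} studied \eqref{eq:hessian} on random regular graphs as a mean-field model for these phenomena. He predicted that $D(\omega)$ has a finite nonzero limit at $\omega=0$ when $z=2d$. Later numerical work cast doubt on this. For $d=3$, Benetti, Parisi, Pietracaprina and Sicuro \cite[Section~III.B]{BPPS} found a peak at the origin that is compatible with a logarithmic divergence; see also \cite{Pernici}. For the degree law $4+\Poi(2)$, which has the same mean, they found what appears to be a power-law divergence. We determine the behaviour of both models.

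\begin{definition}\label{def:iso}
Given $N_o$, let $B_q$ have law $\Bin(N_o,q)$, and put
\begin{equation}\label{eq:Psi}
 \Psi_p(q)=\frac z2q^2-\E(B_q-d)_+=\frac z2(1-q)^2-\frac{z-2d}2-\E(d-B_q)_+ .
\end{equation}
We call $p$ \emph{isostatic} if it has mean $z=2d$, a finite fourth moment and minimal degree $k_*\ge d+1$, and if $\Psi_p>0$ on $(0,1)$.
\end{definition}

We check below that the $2d$-regular law is isostatic for every $d\ge2$, and that $4+\Poi(2)$ is isostatic for $d=3$. From now on $v_0,v_1,\dots$ are independent uniform unit vectors. The height of the plateau is expressed through the distributional equation
\begin{equation}\label{eq:rde}
 X\overset{\mathrm{law}}=v_0^\top\Big(\sum_{j=1}^N\frac{v_jv_j^\top}{X_j}\Big)^{-1}v_0,
\end{equation}
where the $X_j$ are copies of $X$ and all the variables on the right are independent.

\begin{theorem}[Plateau]\label{thm:plateau}
Let $p$ be isostatic with $k_*\ge d+2$, for instance the $2d$-regular law. There is $\omega_0>0$ such that the following hold.
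\begin{enumerate}
\item Equation \eqref{eq:rde} has a solution on $(0,\infty)$, unique up to a multiplicative constant. On $[0,\omega_0]$, the measure $\nu_p$ has a density $D$ satisfying
\begin{equation}\label{eq:D0}
 \lim_{\omega\downarrow0}D(\omega)=D_0:=\frac2\pi\left(\E\Big[\frac1d\tr\Big(\sum_{j=1}^{N_o}\frac{v_jv_j^\top}{X_j}\Big)^{-1}\Big]\;\E\Big[\frac1{X_1+X_2}\Big]\right)^{1/2}\in(0,\infty).
\end{equation}
\item Almost surely, the spectrum of the Hessian of the limiting tree contains $[0,\omega_0^2]$ and is purely absolutely continuous there.
\item Let $D_{\mathrm{loc}}$ be the local density of states at the root of the tree, and let $I(\omega)=\E[D_{\mathrm{loc}}(\omega)^2]/D(\omega)^2$. As $\omega\downarrow0$ outside a null set, $I(\omega)$ tends to infinity if $k_*\le d+3$, and to a finite limit otherwise.
\end{enumerate}
\end{theorem}

The function $I$ is Parisi's localization indicator, with the boundary value taken before the average. He predicted that it diverges at $\omega=0$ although the modes remain extended. For regular graphs, (2) and (3) confirm this for $d=2,3$, and show that there is no divergence for $d\ge4$.

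\begin{theorem}[Onset frequency]\label{thm:onset}
Let $p$ be as in Theorem~\ref{thm:plateau}. Let $p^i\to p$ be degree laws on $\{d+2,d+3,\dots\}$ with bounded fourth moments and with means $2d+\delta_i$, where the $\delta_i$ are all positive or all negative. Put $\omega_i^*=|\delta_i|/(2\pi dD_0)$. Then, for every $x>0$,
\begin{equation}\label{eq:onset}
 \lim_{i\to\infty}\frac{\nu_{p^i}([0,x\omega_i^*])}{D_0\,\omega_i^*}=\int_0^x\sqrt{(1-t^{-2})_+}\dd t+\begin{cases}0&\text{if }\delta_i>0,\\ \pi&\text{if }\delta_i<0.\end{cases}
\end{equation}
\end{theorem}

This is the integrated form of $D(\omega)\approx D_0\sqrt{(1-(\omega^*/\omega)^2)_+}$. The extra term for $\delta_i<0$ represents a mass $|\delta_i|/(2d)$, which is Maxwell's count of the zero modes.

For the last result, let $\xi$ be the first coordinate of $v_0$.

\begin{theorem}[Particles with $d+1$ contacts]\label{thm:buckler}
Let $p$ be isostatic, with $b:=(d+1)p_{d+1}/2\in(0,1)$. Let $\theta_*$ be the unique solution in $(0,1)$ of $b\,\E|\xi|^{\theta}\,\E|\xi|^{-\theta}=1$. Then
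\[
 \nu_p([0,\omega])=\omega^{1-\beta+o(1)}\quad\text{as }\omega\downarrow0,\qquad\text{where }\beta=\frac{1-\theta_*}{1+\theta_*}>0 .
\]
\end{theorem}

\paragraph{The two simulated models.}
For the $2d$-regular law, group the $2d$ trials defining $B_q$ into $d$ pairs. The number of pairs with two successes has mean $dq^2$. It is at least $(B_q-d)_+$, and it is strictly larger when the successes form exactly one pair. Hence $\Psi_p>0$ on $(0,1)$, and Theorem~\ref{thm:plateau} shows that the peak seen in \cite{BPPS,Pernici} has finite height.

For $d=3$ and the law $4+\Poi(2)$, the variable $B_q$ is the sum of independent $\Bin(4,q)$ and $\Poi(2q)$ variables. The second form of \eqref{eq:Psi} gives
\[
 \Psi_p(q)=(1-q)^2e^{-2q}\big(3e^{2q}-3-6q-3q^2+8q^3-2q^4\big),
\]
which is positive on $(0,1)$ because $e^{2q}\ge1+2q+2q^2$. Here $\xi$ is uniform on $[-1,1]$, so $\theta_*=\sqrt{1-b}$ with $b=2e^{-2}$. The divergence seen in \cite{BPPS} is therefore real, and its exponent is $\beta=0.0787\ldots$ The fit reported there, at frequencies above $10^{-2}$, was $\beta\approx0.3$.

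\subsection{Related work}

Wyart, Nagel and Witten \cite{WNW} explained the plateau and the law $\omega^*\propto\delta$ by a heuristic variational argument. The square-root onset in Theorem~\ref{thm:onset} is the one predicted by effective medium theory \cite{Wyart,DLW}. The cavity equations for \eqref{eq:hessian}, including the scale-invariant equation \eqref{eq:rde}, are in \cite{Parisi}. So is the observation that nearly coplanar springs produce power-law tails, of which Lemma~\ref{lem:frame} is a rigorous weighted form.

The rigorous results on this model that we know concern either large dimension or the kernel. When $d\to\infty$ with $z/d$ fixed, the spectral measure tends to a Marchenko--Pastur law \cite{PC,DL}. This gives no information on $\omega\to0$ at fixed $d$. At fixed $d$, Peled \cite{Peled} uses the resolvent recursion on Galton--Watson trees to study the kernel of the Hessian, in connection with the rigidity of random graphs.

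For adjacency operators of Galton--Watson trees, Bordenave, Lelarge and Salez \cite{BLS} computed the atom at zero, through a function analogous to $\Psi_p$. Coste and Salez \cite{CS} gave criteria for extended states at zero. Their work is the closest to ours in method, since it studies the recursion at a vanishing spectral parameter and uses a mass-transport identity similar to \eqref{eq:sumrule}. Its conclusion is that the mass near zero, atom excluded, is not $o(\omega)$. To decide between a plateau and a logarithmic divergence, we also need upper bounds and convergence of the message.

We borrow several standard tools. These are the hyperbolic weight $W$ of Section~\ref{sec:criterion}, used for the Anderson model in \cite{FHS}, the moment criterion for absolute continuity \cite{Klein}, bivariate distributional equations \cite{AB}, and the change of measure behind Kesten's tail estimates \cite{Kesten}.

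\subsection{Extensions}
Three questions are not answered here.
\begin{enumerate}
\item For fixed $\delta>0$, we do not describe the small density of states below $\omega^*$, which is studied numerically in \cite{BPPS}.
\item We give no rate of convergence in \eqref{eq:D0}, and so we do not describe the shape of the peak.
\item Contact networks of actual packings have short cycles and correlated directions. Our proofs use both the tree structure and the independence of the directions.
\end{enumerate}

\subsection{Organization of the paper}
Section~\ref{sec:tree} defines the limiting operator. Section~\ref{sec:recursion} derives the recursion and classifies the solutions of \eqref{eq:rde}. Section~\ref{sec:criterion} reduces Theorems~\ref{thm:plateau} and~\ref{thm:onset} to a tightness statement, which is proved in Section~\ref{sec:tight}. Section~\ref{sec:buckler} proves Theorem~\ref{thm:buckler}, and Section~\ref{sec:limit} relates the tree to the finite graphs.

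\section{The tree of springs and its spectral measure}\label{sec:tree}

All degree laws below have minimal degree at least $d+1$. The constants $c,C>0$ may change from line to line. They may depend on $d$ and on the degree law, or sequence of laws, under consideration. They never depend on the parameters $\eta,\lambda,t$ or on the index in a sequence.

\begin{definition}
A \emph{branch} is a Galton--Watson tree whose offspring law is that of $N$. The \emph{limiting tree} consists of a root $o$ joined to the roots of $N_o$ independent branches. In both cases the edges carry independent uniform unit vectors.
\end{definition}

Formula \eqref{eq:hessian} defines a nonnegative operator $M$ on the finitely supported functions from the vertex set $V$ of the limiting tree to $\C^d$. It is bounded if the degrees are bounded. In general, it is the weighted adjacency operator of a locally finite unimodular network on $V\times\{1,\dots,d\}$. We use two standard facts about such networks; see \cite[Lemma~2.3 and Section~5]{AL} and \cite[Proposition~2.2]{Bordenave}. Their symmetric weighted adjacency operators are almost surely essentially self-adjoint on finitely supported functions. Also, a property that holds almost surely at the root holds almost surely at every vertex.

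We keep the notation $M$ for the closure. Deleting the edges at $o$ is a perturbation of finite rank, so the Hessian of a branch is also essentially self-adjoint.

The local spectral measure $\nu_o$ and its average are defined by
\[
 \int f\dd\nu_o=\frac1d\tr f(\sqrt M)_{oo},\qquad \nu_p=\E\,\nu_o,
\]
where the subscript denotes a $d\times d$ block. The density of $\nu_o$ is the function $D_{\mathrm{loc}}$ of Theorem~\ref{thm:plateau}. For $\eta$ in the half-plane $\HH=\{\re\eta>0\}$, put
\begin{equation}\label{eq:S}
 S_\eta=\int\frac{\eta}{\omega^2+\eta^2}\dd\nu_o(\omega)=\frac12\int\Big(\frac1{\eta+\mathrm i\omega}+\frac1{\eta-\mathrm i\omega}\Big)\dd\nu_o(\omega),\qquad s(\eta)=\E S_\eta .
\end{equation}
Then $S_\eta\in\HH$ and $|S_\eta|\le1/\re\eta$. The function $\omega\mapsto\frac1\pi\re S_{\eps+\mathrm i\omega}$ is the Poisson integral of the symmetrization of $\nu_o$. By Fatou's theorem, $S_{\eps+\mathrm i\omega}$ has a limit as $\eps\downarrow0$ for almost every $\omega>0$, and $\frac2\pi$ times the real part of this limit is the density of the absolutely continuous part of $\nu_o$.

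\section{The cavity recursion and Maxwell's count}\label{sec:recursion}

Let $M'$ be the Hessian of a branch with root $r$, and let $v_0$ be independent of it. The \emph{cavity message} and its shifted version are
\[
 X_\eta=\eta\,v_0^\top(M'+\eta^2)^{-1}_{rr}\,v_0,\qquad Z_\eta=\eta+X_\eta .
\]
We often omit the subscript. As in \eqref{eq:S}, $X_\eta$ lies in $\HH$, satisfies $|X_\eta|\le1/\re\eta$, is continuous in $\eta$, and is positive for real $\eta$. With $X'$ an independent copy of $X$, we set
\[
 g(\eta)=\E\frac1{\eta+X+X'},\qquad\delta=z-2d .
\]

\begin{proposition}\label{prop:rec}
There are copies $Z_j$ of $Z$, independent of each other, of the number of terms and of the directions $v_j$, such that
\begin{equation}\label{eq:rec}
 X=v_0^\top\Big(\eta+\sum_{j=1}^N\frac{v_jv_j^\top}{Z_j}\Big)^{-1}v_0,\qquad
 S=\frac1d\tr\Big(\eta+\sum_{j=1}^{N_o}\frac{v_jv_j^\top}{Z_j}\Big)^{-1}.
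\end{equation}
Moreover,
\begin{equation}\label{eq:sumrule}
 \frac z{2d}\,g(\eta)-s(\eta)=\frac{\delta}{2d\eta}.
\end{equation}
\end{proposition}

\begin{proof}
Let $v_j$ be the direction of the $j$th edge at the root, and let $X_j$ be the message of the $j$th branch in the direction $v_j$. The law of a branch is invariant under a common rotation of all its directions. Hence, given the degree and the $v_j$, the $X_j$ are independent copies of $X$.

Pinning the root adds $v_jv_j^\top$ to the root block of the $j$th branch. By the Sherman--Morrison formula, this replaces the resolvent entry $X_j/\eta$ by $X_j/Z_j$. The Schur complement of $M+\eta^2$ at the root is thus
\[
 \eta^2+\sum_jv_jv_j^\top\Big(1-\frac{X_j}{Z_j}\Big)=\eta\Big(\eta+\sum_j\frac{v_jv_j^\top}{Z_j}\Big).
\]
The same computation applies to a branch, which proves \eqref{eq:rec}.

Let $G$ be the inverse matrix in the formula for $S$, and let $X_j'=v_j^\top(\eta+\sum_{i\ne j}v_iv_i^\top/Z_i)^{-1}v_j$. The Sherman--Morrison formula and the identity $\tr(GG^{-1})=d$ give
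\begin{equation}\label{eq:lev}
 \rho_j:=\frac{v_j^\top Gv_j}{Z_j}=\frac{X_j'}{Z_j+X_j'},\qquad\sum_{j=1}^{N_o}\rho_j=d-d\eta S .
\end{equation}
By the definition of the law of $N$, for bounded $f$,
\begin{equation}\label{eq:bias}
 \E\sum_{j=1}^{N_o}f(Z_j,X'_j)=z\,\E f(Z,X').
\end{equation}
Therefore $d-d\eta s=z\,\E\frac{X'}{\eta+X+X'}$, which equals $\frac z2(1-\eta g)$ by symmetry. This is \eqref{eq:sumrule}.
\end{proof}

We record an energy identity, in which the dot product is bilinear. Suppose that $\re\alpha\ge0$, that $Z_j\in\HH$, and that $v_1,\dots,v_N$ span $\R^d$. The matrix $A=\alpha+\sum_jv_jv_j^\top/Z_j$ is invertible, because its Hermitian part is positive definite. With $u=A^{-1}v_0$ and $\sigma_j=(v_j\cdot u)/Z_j$, we have
\begin{equation}\label{eq:energy}
 v_0=\alpha u+\sum_j\sigma_jv_j,\qquad v_0^\top A^{-1}v_0=\bar\alpha|u|^2+\sum_jZ_j|\sigma_j|^2 .
\end{equation}
The first identity is $Au=v_0$. The second follows by conjugating it and taking the product with $u$.

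\begin{proposition}\label{prop:unique}
Suppose that $z=2d$ and $k_*\ge d+2$. Any two positive solutions of \eqref{eq:rde} agree in law up to a constant factor. Every solution with values in $\HH$ is a constant complex multiple of a positive solution.
\end{proposition}

\begin{proof}
Write $F(Y)$ for the right side of \eqref{eq:rde} with inputs $Y_1,\dots,Y_N$. On positive inputs, $F$ is nondecreasing and homogeneous of degree one, and
\begin{equation}\label{eq:thomson}
 F(Y)=\min\Big\{\sum_jY_ja_j^2:\ a\in\R^N,\ \sum_ja_jv_j=v_0\Big\}.
\end{equation}

\emph{Step 1: a supersolution is a solution.}
Let $Y_0,Y_1,\dots$ be i.i.d.\ with an arbitrary law on $(0,\infty)$. The computation in \eqref{eq:lev} and \eqref{eq:bias}, carried out with $\eta=0$, gives
\[
 \E\frac{F(Y)}{F(Y)+Y_0}=\frac dz=\frac12=\E\frac{Y_1}{Y_1+Y_0}.
\]
Suppose that $\widehat Y$ has the law of $Y_1$, and that either $\widehat Y\le F(Y)$ almost surely or $\widehat Y\ge F(Y)$ almost surely. Take $Y_0$ independent of both variables. Since $t\mapsto t/(t+Y_0)$ is strictly increasing, it follows that $\widehat Y=F(Y)$ almost surely.

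\emph{Step 2: positive solutions.}
The couplings of two positive solutions form a convex, weakly compact set. Applying $F$ to both coordinates of i.i.d.\ pairs, with the same $N$ and the same directions, maps this set continuously into itself. The Schauder--Tychonoff theorem gives an invariant coupling. Let $(Y_j,Y_j')$ be i.i.d.\ with that law.

Fix $t>0$ and put $U_j=\max(Y_j,tY_j')$. The variable $\max(F(Y),tF(Y'))$ has the law of $U_1$ and is at most $F(U)$. By Step~1, it equals $F(U)$. On the other hand, increasing some inputs strictly adds a nonzero positive semidefinite matrix to the inverse in \eqref{eq:rde}. This increases $F$ strictly for almost every $v_0$. Hence the event $\{Y_1>tY_1',\ Y_2<tY_2'\}$ has probability zero. As $t$ is arbitrary, $Y_1/Y_1'$ is almost surely constant.

\emph{Step 3: complex solutions.}
Let the $Y_j$ be i.i.d.\ copies of a solution in $\HH$, and use \eqref{eq:energy} with $\alpha=0$ and $Z_j=Y_j$. The vector $\re\sigma$ is admissible in \eqref{eq:thomson}, so
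\[
 \re F(Y)\ge F(\re Y)+\sum_j(\re Y_j)(\im\sigma_j)^2 .
\]
The left side has the law of $\re Y_1$. By Step~1, $\re Y_1$ is a positive solution and all the $\sigma_j$ are real.

Now $\sigma_j=b_j\cdot v_0$, where $b_j=A^{-1}v_j/Y_j$ is independent of $v_0$. The vectors $b_j$ are therefore real. Since $N\ge d+1$, we can write $v_{d+1}=\sum_{j\le d}c_jv_j$ with nonzero real coefficients, and then
\[
 b_{d+1}=\sum_{j\le d}c_j\frac{Y_j}{Y_{d+1}}\,b_j .
\]
As $b_1,\dots,b_d$ form a real basis, $Y_1/Y_{d+1}$ is real. Two independent copies of $Y_1$ thus have the same argument, and so the argument is deterministic.
\end{proof}

\section{The plateau criterion}\label{sec:criterion}

We measure how close a message is to the boundary of $\HH$ by
\[
 W(x)=\frac{1+|x|^2}{\re x}\ge2 .
\]
The sublevel sets of $W$ are compact in $\HH$. We will show that a bound on $\E W(Z)^{1/2}$ is enough to identify the limit of $s(\eta)$. The first step is a pair of lemmas on random directions.

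\begin{lemma}\label{lem:frame}
Fix $k\ge d$. Let $w_1,\dots,w_k>0$ be i.i.d.\ and independent of the directions. Then, for $t>0$,
\[
 \Prob\Big(\tr\Big(\sum_{j=1}^k\frac{v_jv_j^\top}{w_j}\Big)^{-1}>t\Big)\le C_k\Big(\E\min\big\{1,\sqrt{w_1/t}\big\}\Big)^{k-d+1},
\]
where $C_k$ depends only on $k$ and $d$.
\end{lemma}

\begin{proof}
Condition on the weights, and label them so that $w_1\le\dots\le w_k$. Write $v_j=\gamma_j/|\gamma_j|$ with standard Gaussian vectors $\gamma_j$. The event $\max_j|\gamma_j|\le1$ has positive probability and is independent of the $v_j$. On this event, $B=\sum_j\gamma_j\gamma_j^\top/w_j$ is smaller than the matrix in the statement. The conditional probability we want is thus at most $C_k\Prob((B^{-1})_{11}>t/d)$.

Let $\Lambda=\mathrm{diag}(1/w_j)$. Let $\Gamma$ be the $k\times d$ matrix with rows $\gamma_j$, and let $y$ be its first column. Then $1/(B^{-1})_{11}=y^\top\Lambda^{1/2}P\Lambda^{1/2}y$, where $P$ projects onto the orthogonal complement of the last $d-1$ columns of $\Lambda^{1/2}\Gamma$. The matrix $\Lambda^{1/2}P\Lambda^{1/2}$ is independent of $y$ and differs from $\Lambda$ by a matrix of rank $d-1$. By interlacing, its $k-d+1$ largest eigenvalues are at least $1/w_d,\dots,1/w_k$. Diagonalizing it gives
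\[
 \Prob\big((B^{-1})_{11}>t/d\big)\le\prod_{j=d}^k\Prob(y_1^2<dw_j/t)\le C_k\prod_{j=d}^k\min\big\{1,\sqrt{w_j/t}\big\}.
\]
Bound this by the sum of the same products over all sets of $k-d+1$ indices, and average over the weights.
\end{proof}

The next lemma is a reverse H\"older inequality: a moment of order $1/2$ controls a tail of higher order.

\begin{lemma}\label{lem:reverse}
Let $w_1,w_2,\ldots\ge1$ be i.i.d., independent of $N$ and of the directions, with $K=\E w_1^{1/2}<\infty$. Let $T\ge0$ be a function of $N$ and $(w_j,v_j)_{j\ge1}$ such that $\Prob(T>t)\le C_0K^2/t$ for all $t>0$. Suppose that $w_0$ has the law of $w_1$ and that
\begin{equation}\label{eq:hyp}
 (v_0\cdot h)^2\,w_0\le15\Big(T+\sum_{j=1}^Nw_j(v_j\cdot h)^2\Big)\qquad\text{for every unit vector }h\in\R^d.
\end{equation}
Then $\Prob(w_0>t)\le C(K^2/t)^{2/3}$. Moreover, $\Prob(w_0>L)\le c$ implies $K\le2\sqrt L$. The constants depend only on $d$, $C_0$ and an upper bound for $\E N^3$.
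\end{lemma}

\begin{proof}
Let $w'\ge w''$ be the two largest of $w_1,\dots,w_N$, and put $U'=T+Nw'$ and $U''=T+Nw''$. Since $\Prob(w_1>t)\le K/\sqrt t$, union bounds give
\[
 \Prob(U'>t)\le CK/\sqrt t,\qquad\Prob(U''>t)\le CK^2/t .
\]
In particular $\E (U'')^{3/4}\le CK^{3/2}$.

Apply \eqref{eq:hyp} first with $v_0$ in place of $h$. Then apply it with a vector $h$ orthogonal to the direction carrying $w'$, chosen independently of $v_0$. We see that $w_0>15t$ forces both $U'>t$ and $(v_0\cdot h)^2\le U''/t$. Since $\Prob(|\xi|\le r)\le Cr$, integrating over $v_0$ and using H\"older's inequality gives
\[
 \Prob(w_0>15t)\le\frac C{\sqrt t}\,\E\big[\sqrt{U''}\,\one_{U'>t}\big]\le\frac C{\sqrt t}\big(\E (U'')^{3/4}\big)^{2/3}\,\Prob(U'>t)^{1/3}\le C\Big(\frac K{\sqrt t}\Big)^{4/3}.
\]
This is the first claim. It implies $\E w_0^{3/5}\le CK^{6/5}$. By H\"older's inequality again, $K\le\sqrt L+CK\,\Prob(w_0>L)^{1/6}$, which gives the second claim.
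\end{proof}

We do not yet know the typical size of the message, so we work at an arbitrary scale $\lambda$ with $|\eta|\le\lambda\le2/|\eta|$. Put
\[
 \tX=X/\lambda,\qquad\tZ=Z/\lambda,\qquad\alpha=\eta\lambda .
\]
Then $|\alpha|\le2$ and $|\tZ-\tX|\le1$. The recursion \eqref{eq:rec} holds for $\tX$ and $S/\lambda$, with $\alpha$ and $\tZ_j$ in place of $\eta$ and $Z_j$.

\begin{lemma}\label{lem:tails}
Suppose that all degrees are at least $k$, for some fixed $k\ge d+2$, and let $K=\E W(\tZ)^{1/2}$. Then, for $t>0$,
\begin{gather}
 \Prob\big(W(\tZ)>t\big)\le C(K^2/t)^{2/3},\label{eq:tailW}\\
 \Prob\big(|S|>\lambda t\big)\le C(K^2/t)^{(k-d+1)/2},\qquad
 \Prob\Big(\frac\lambda{|\eta+X+X'|}>t\Big)\le C(K^2/t)^{4/3}.\label{eq:tailS}
\end{gather}
Moreover, $\Prob(W(\tZ)>L)\le c$ implies $K\le2\sqrt L$.
\end{lemma}

\begin{proof}
We have $K<\infty$ because $Z$ is bounded and $\re Z\ge\re\eta$. Let $w_j=W(\tZ_j)$ and $T=\tr(\sum_{j\le N}v_jv_j^\top/w_j)^{-1}$. Keeping only $d+1$ terms of the sum, we get $\Prob(T>t)\le CK^2/t$ from Lemma~\ref{lem:frame}.

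Use \eqref{eq:energy} for the rescaled recursion. Since $(\re\tZ_j)|\sigma_j|^2=(|v_j\cdot u|^2+|\sigma_j|^2)/w_j$, we obtain
\[
 \re\tX\ge\frac{|u|^2}T+\sum_j\frac{|\sigma_j|^2}{w_j}.
\]
As $|\tX|\le|u|$, it follows that $|\tX|^2\le T\re\tX$, and in particular $|\tX|\le T$. Next, take the product of the first identity in \eqref{eq:energy} with a real unit vector $h$. The Cauchy--Schwarz inequality gives
\[
 (v_0\cdot h)^2\le\Big(4T+\sum_jw_j(v_j\cdot h)^2\Big)\re\tX .
\]
Together these bounds show that $(v_0\cdot h)^2W(\tX)\le5T+\sum_jw_j(v_j\cdot h)^2$. Since $W(\tZ)\le3W(\tX)$, Lemma~\ref{lem:reverse} applies to $w_0=W(\tZ)$. This proves \eqref{eq:tailW} and the last assertion.

The proof of $|\tX|\le T$ works for any unit vector $v_0$, and also with $N_o$ terms. Hence $|S|/\lambda\le\tr(\sum_{j\le k}v_jv_j^\top/w_j)^{-1}$, and Lemma~\ref{lem:frame} gives the first bound in \eqref{eq:tailS}. Finally, with $Z'=\eta+X'$ we have $|\eta+X+X'|\ge\max(\re Z,\re Z')$. So $\lambda/|\eta+X+X'|\le\min(W(\tZ),W(\tZ'))$, and the second bound follows from \eqref{eq:tailW}.
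\end{proof}

Fix $p$ as in Theorem~\ref{thm:plateau}. We call a sequence $(p^i,\eta_i)$ \emph{admissible} if the laws $p^i$ live on $\{d+2,d+3,\dots\}$, have bounded fourth moments and converge to $p$, if $\eta_i\to0$ in $\HH$, and if $\delta_i/(2d\eta_i)$ has a real limit $\kappa$. A superscript $i$ refers to the pair $(p^i,\eta_i)$, and $K^i=\E W(Z^i)^{1/2}$.

\begin{proposition}[Plateau criterion]\label{prop:criterion}
Suppose that $K^i$ is bounded along an admissible sequence. Then \eqref{eq:rde} has a unique positive solution $X^*$ for which the two expectations in \eqref{eq:D0} are finite and equal. Let $s^*$ be their common value, and let $S^*$ be the variable inside the first one. If $\mu>0$ solves $1/\mu-\mu=\kappa/s^*$, then
\[
 Z^i\to\mu X^*\ \text{ and }\ S^i\to\mu S^*\ \text{ in law},\qquad s^i\to\mu s^*,\qquad K^i\to\E W(\mu X^*)^{1/2}.
\]
\end{proposition}

\begin{proof}
The laws of $Z^i$ are tight in $\HH$. Pass to a convergent subsequence. When the directions span $\R^d$, the right sides of \eqref{eq:rec} are continuous in $\eta\in\overline\HH$ and $Z_j\in\HH$. Hence the limit solves \eqref{eq:rde}. By Proposition~\ref{prop:unique}, it equals $\mu X^*$ for some $\mu\in\HH$ and some positive solution $X^*$.

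By Lemma~\ref{lem:tails} with $\lambda=1$, the variables $W(Z)^{1/2}$, $S$ and $1/(\eta+X+X')$ are uniformly integrable along the sequence. Their expectations therefore converge, and the two expectations in \eqref{eq:D0} are finite. Rescaling $X^*$ multiplies one of them and divides the other by the same factor, so exactly one normalization makes them equal. With this normalization, $s^i\to\mu s^*$ and $g^i\to s^*/\mu$.

Now \eqref{eq:sumrule} gives $1/\mu-\mu=\kappa/s^*$. This equation has one positive and one negative root, and $\mu\in\HH$. The limit is thus the same along all subsequences.
\end{proof}

It remains to check the hypothesis of the criterion. It is enough to do so for real $\eta$.

\begin{proposition}\label{prop:tight}
For $0<\eta\le1$, let $\lambda_\eta$ be a median of $Z_\eta$.
\begin{enumerate}
\item If $p$ is isostatic, the family $(\log(Z_\eta/\lambda_\eta))_{0<\eta\le1}$ is tight.
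\item Along any admissible sequence with real $\eta_i$, the numbers $K^i$ are bounded.
\end{enumerate}
\end{proposition}

Here is the idea for the $2d$-regular tree. On a logarithmic scale, the recursion returns the median of its $2d-1$ inputs, up to an error of order one. This alone does not exclude a law that splits into two distant halves. To rule this out, we estimate the determinant of the matrix in \eqref{eq:rec} in two ways. The comparison shows that, among $2d$ independent copies of $\log Z$, keeping the $d$ largest gains only $O(1)$ on average over keeping the larger one in each of $d$ fixed pairs. The spread of $\log Z$ is therefore bounded. Then $s\asymp\lambda_\eta$ and $g\asymp1/\lambda_\eta$, and \eqref{eq:sumrule} forces $\lambda_\eta\asymp1$. The full proof is in Section~\ref{sec:tight}. We first deduce the two theorems.

\begin{proof}[Proof of Theorem~\ref{thm:plateau}]
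Keep $p$ fixed, so that every sequence $\eta_i\to0$ in $\HH$ is admissible with $\kappa=0$ and $\mu=1$. The function $K(\eta)=\E W(Z_\eta)^{1/2}$ is continuous on $\HH$, by dominated convergence. By Propositions~\ref{prop:tight} and~\ref{prop:criterion}, $X^*$ exists, and $K(\eta)\to K^*:=\E W(X^*)^{1/2}$ as $\eta\downarrow0$ along the reals.

No sequence $\eta_i\to0$ in $\HH$ can satisfy $K(\eta_i)=K^*+1$, since the criterion would then give $K(\eta_i)\to K^*$. So $K$ omits this value on some half-disk $\HH_r=\{\eta\in\HH:|\eta|<r\}$ with $r\le1$. The half-disk is connected, hence
\[
 K<K^*+1\quad\text{on }\HH_r .
\]
The criterion now applies to every sequence tending to zero, and gives
\begin{equation}\label{eq:full}
 S_\eta\to S^*\text{ in law}\quad\text{and}\quad s(\eta)\to s^*\qquad\text{as }\eta\to0\text{ in }\HH .
\end{equation}

Put $\omega_0=r/3$. By \eqref{eq:tailS}, $\E|S_\eta|^{5/4}$ is bounded on $\HH_r$. Fatou's lemma shows that, almost surely,
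\[
 \liminf_{\eps\downarrow0}\int_{-2\omega_0}^{2\omega_0}|S_{\eps+\mathrm i\omega}|^{5/4}\dd\omega<\infty .
\]
The Poisson integrals of the symmetrization of $\nu_o$ converge weakly to that measure. Along a subsequence, they also converge weakly in $L^{5/4}(-2\omega_0,2\omega_0)$. Hence $\nu_o$ is absolutely continuous on $[0,\omega_0]$. The same holds at every vertex, so $M$ is purely absolutely continuous on $[0,\omega_0^2]$.

By Fubini's theorem, for $\omega\in(0,\omega_0)$ outside a null set, $S_{\eps+\mathrm i\omega}$ converges almost surely, and $D_{\mathrm{loc}}(\omega)=\frac2\pi\lim_\eps\re S_{\eps+\mathrm i\omega}$. Uniform integrability gives
\[
 D(\omega)=\E D_{\mathrm{loc}}(\omega)=\frac2\pi\lim_{\eps\downarrow0}\re s(\eps+\mathrm i\omega).
\]
By \eqref{eq:full}, this tends to $2s^*/\pi=D_0$ as $\omega\downarrow0$. Setting $D=D_0$ on the null set proves (1).

The laws of $Z_\eta$, $\eta\in\HH_r$, are tight in $\HH$. By \eqref{eq:rec} and \eqref{eq:energy}, so are the laws of $S_\eta$. Thus $D_{\mathrm{loc}}(\omega)>0$ almost surely for almost every $\omega\le\omega_0$, which completes (2).

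Finally, \eqref{eq:full} shows that $D_{\mathrm{loc}}(\omega)\to\frac2\pi S^*$ in law. If $k_*\ge d+4$, the exponent $(k_*-d+1)/2$ in \eqref{eq:tailS} exceeds $2$, so the second moments converge to a finite limit. Otherwise, work on the event $N_o=k_*$ and let $h$ be a unit vector orthogonal to $v_1,\dots,v_{d-1}$. Then
\[
 d\,S^*\ge\Big(\sum_{j=d}^{k_*}\frac{(v_j\cdot h)^2}{X_j^*}\Big)^{-1}.
\]
The terms of the sum are independent, and each is below $1/t$ with probability at least $ct^{-1/2}$ for $t\ge1$. Hence $\Prob(S^*>t)\ge ct^{-(k_*-d+1)/2}\ge ct^{-2}$. So $\E(S^*)^2=\infty$, and $I(\omega)\to\infty$ by Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:onset}]
Since $D_0=2s^*/\pi$, we have $\omega_i^*=|\delta_i|/(4ds^*)$. Fix $y>0$ and take $\eta_i=y\omega_i^*$. The sequence is admissible with $\kappa=\pm2s^*/y$, the sign being that of $\delta_i$. Define measures by $\tau_i(J)=\nu_{p^i}(\omega_i^*J)/(D_0\omega_i^*)$. Propositions~\ref{prop:tight} and~\ref{prop:criterion} give
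\[
 \int\frac{y}{t^2+y^2}\dd\tau_i(t)=\frac{s^i}{D_0}\longrightarrow\frac\pi2\cdot\frac{\sqrt{1+y^2}\mp1}y .
\]
On the other hand, the substitution $u=1/t$ gives
\[
 \int_1^\infty\frac{y\sqrt{1-t^{-2}}}{t^2+y^2}\dd t=\int_0^1\frac{y\sqrt{1-u^2}}{1+y^2u^2}\dd u=\frac\pi2\cdot\frac{\sqrt{1+y^2}-1}y,
\]
and an atom of mass $\pi$ at zero contributes $\pi/y$.

The measures $\tau_i/(1+t^2)$ have bounded mass on the compact space $[0,\infty]$. By uniqueness of Stieltjes transforms, the continuous functions $(1+t^2)/(t^2+y^2)$, $y>0$, determine finite measures on that space. Hence $\tau_i$ converges vaguely to the measure described by the right side of \eqref{eq:onset}. That measure has no atom at $x>0$, which proves the theorem.
\end{proof}

\section{Proof of the tightness of the message}\label{sec:tight}

We now prove Proposition~\ref{prop:tight}. Throughout this section $0<\eta\le1$, so that $\eta\le Z\le2/\eta$. In particular $\lambda_\eta$ is an allowed scale in Lemma~\ref{lem:tails}.

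\begin{lemma}\label{lem:spread}
Let $q(t)=\Prob(\log Z\le t)$. Then
\[
 \int_{\log\eta}^{\log(2/\eta)}\Psi_p(q(t))\dd t\le C-\frac\delta2\log\frac2\eta,
\]
where $C$ depends only on $d$ and on an upper bound for $z$.
\end{lemma}

\begin{proof}
For $J\subset\{1,\dots,N_o\}$, let $\Gamma_J\in[0,1]$ be the Gram determinant of $(v_j)_{j\in J}$. The Cauchy--Binet formula gives
\[
 Q:=\det\Big(\eta+\sum_{j=1}^{N_o}\frac{v_jv_j^\top}{Z_j}\Big)=\sum_{|J|\le d}Q_J,\qquad Q_J=\eta^{d-|J|}\,\Gamma_J\prod_{j\in J}Z_j^{-1}.
\]

\emph{Upper bound.} Consider the probability weights $Q_J/Q$. Differentiating $\log Q$ with respect to $\log Z_j$ shows that the sets containing $j$ have total weight $\rho_j$, defined in \eqref{eq:lev}. The entropy of the weights is at most $N_o\log2$, and $Q_J\le\prod_{j\in J}Z_j^{-1}$. Therefore
\[
 \log Q=\sum_J\frac{Q_J}Q\log\frac Q{Q_J}+\sum_J\frac{Q_J}Q\log Q_J\le N_o\log2-\sum_j\rho_j\log Z_j .
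\]
Put $\Phi=\E[\log Q+\sum_j\log Z_j]$. Let $Z'=\eta+X'$ and $Z_+=\max(Z,Z')$. By \eqref{eq:bias} and symmetry,
\begin{align*}
 \Phi-z\log2&\le z\,\E\frac{Z\log Z}{Z+Z'-\eta}=\frac z2\,\E\frac{Z\log Z+Z'\log Z'}{Z+Z'-\eta}\\
 &\le\frac z2\,\E\Big[\log Z_++\frac{\eta\log Z_+}{Z+Z'-\eta}\Big]\le\frac z2\,\E\log Z_++\frac z2 .
\end{align*}
The last step uses $Z+Z'-\eta\ge Z_+$.

\emph{Lower bound.} Let $J_0$ index the $d$ smallest of the $Z_j$, with ties broken by index. This set is independent of the directions, so $\E\log\Gamma_{J_0}$ is a constant depending only on $d$. The constant is finite, since the Gram determinant of $d$ independent uniform unit vectors is a product of Beta variables. From $Q\ge Q_{J_0}$ we get $\Phi\ge\E\sum_{j\notin J_0}\log Z_j-C$. The two bounds together give
\begin{equation}\label{eq:compare}
 \E\sum_{j\notin J_0}\log Z_j-\frac z2\,\E\log Z_+\le C .
\end{equation}

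Write each logarithm in \eqref{eq:compare} as $\log x=\log\eta+\int_{\log\eta}^{\log(2/\eta)}\one_{\log x>t}\dd t$. Given $N_o$, the number $B$ of indices with $\log Z_j\le t$ has law $\Bin(N_o,q(t))$. The number of $j\notin J_0$ with $\log Z_j>t$ is $N_o-d-(B-d)_+$. Also $\Prob(\log Z_+>t)=1-q(t)^2$. The left side of \eqref{eq:compare} therefore equals
\[
 \frac\delta2\log\eta+\int_{\log\eta}^{\log(2/\eta)}\Big(\frac\delta2+\Psi_p(q(t))\Big)\dd t,
\]
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tight}]
For an isostatic law, $\delta=0$ and $\Psi_p\ge0$. By continuity, $\Psi_p\ge c_\eps>0$ on $[\eps,1-\eps]$. Lemma~\ref{lem:spread} shows that the interval $\{t:\eps\le q(t)\le1-\eps\}$ has length at most $C/c_\eps$, uniformly in $\eta$. This proves (1).

Now consider an admissible sequence with real $\eta_i$. Since $d\ge2$, we have $(B_q-d)_+\le\binom{B_q}3$, whose mean is at most $Cq^3$. Next, $B_q<d$ requires three failures among the first $d+2$ trials, so $\E(d-B_q)_+\le C(1-q)^3$. The two forms of \eqref{eq:Psi} then give $\Psi_{p^i}\ge-|\delta_i|$ on fixed neighbourhoods of $0$ and $1$. In addition, $\Psi_{p^i}\to\Psi_p$ uniformly. For each $\eps$ and all large $i$, we thus have $\Psi_{p^i}\ge-|\delta_i|$ on $[0,1]$ and $\Psi_{p^i}\ge c_\eps/2$ on $[\eps,1-\eps]$. As $|\delta_i|\log(2/\eta_i)\to0$, the argument for (1) shows that $\log(Z^i/\lambda^i)$ is tight, where $\lambda^i$ is a median of $Z^i$.

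Drop the index and work at the scale $\lambda$. Tightness and the last assertion of Lemma~\ref{lem:tails} give $\E W(\tZ)^{1/2}\le C$. By \eqref{eq:tailS}, $s\le C\lambda$ and $g\le C/\lambda$. Conversely, tightness gives
\begin{equation}\label{eq:lower}
 \frac s\lambda\ge\E\Big(2+\sum_{j=1}^{N_o}\frac1{\tZ_j}\Big)^{-1}\ge c,\qquad\lambda g\ge\E\frac1{\tZ+\tZ'}\ge c .
\end{equation}
The right side of \eqref{eq:sumrule} is bounded, so $c\lambda\le C/\lambda+C$ and $c/\lambda\le C\lambda+C$. Hence $\lambda$ stays in a compact subset of $(0,\infty)$. Since $W(Z)\le\max(\lambda,1/\lambda)\,W(\tZ)$, this proves (2).
\end{proof}

\section{Particles with $d+1$ contacts}\label{sec:buckler}

We prove Theorem~\ref{thm:buckler}. A particle with $d+1$ contacts, $d$ of which are nearly coplanar, is called a \emph{buckler} \cite{CCPZ}. It multiplies the message by a large factor, and chains of such particles give the message a heavy tail.

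Let $\xi'$ be an independent copy of $\xi$, and put $a=\xi/\xi'$ and $m(\theta)=b\,\E|a|^\theta$. The variable $\log|a|$ is symmetric and nondegenerate, and $\E|\xi|^{-\theta}$ is finite exactly for $\theta<1$. So $m$ increases continuously from $b$ to infinity on $[0,1)$, and $\theta_*$ is well defined.

We take real $\eta\le1$ and work at the scale $\lambda=\lambda_\eta$, with $\alpha=\eta\lambda$. By Proposition~\ref{prop:tight}(1), $\log\tZ$ is tight.

\medskip
\paragraph{Step 1: the scale.}
A positive definite matrix $A$ satisfies $v^\top A^{-1}v\ge(v\cdot h)^2/(h^\top Ah)$. Hence, for every unit vector $h$,
\begin{equation}\label{eq:test}
 \frac{(v_0\cdot h)^2}{\tZ}\le\alpha+\sum_{j=1}^N\frac{(v_j\cdot h)^2}{\tZ_j}.
\end{equation}
So $w_0=1+1/\tZ$ satisfies \eqref{eq:hyp} with $T=1$. Lemma~\ref{lem:reverse} and tightness give $\Prob(1/\tZ>t)\le Ct^{-2/3}$. It follows that $\lambda g\le\E\min(1/\tZ,1/\tZ')\le C$. The bounds \eqref{eq:lower} still hold, and $s=g$ by \eqref{eq:sumrule}. We conclude that
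\begin{equation}\label{eq:scale}
 c\le\lambda s\le C,\qquad\lambda\le C,\qquad\eta^2\le\alpha\le C\eta .
\end{equation}

\medskip
\paragraph{Step 2: the upper bound.}
Fix $0<\theta<\theta_*$. Put $K_\theta=\E\tZ^{\theta/2}$ and $\phi(t)=\E\min\{1,(\tZ/t)^{1/2}\}$.

On the event $N=d$, write $v_0=\sum_{j\le d}a_jv_j$. By \eqref{eq:thomson}, $\tX\le\sum_ja_j^2\tZ_j$. Here $a_j=(v_0\cdot h)/(v_j\cdot h)$ with $h$ orthogonal to the other $d-1$ directions, so $a_j$ has the law of $a$. Since $d\,\Prob(N=d)=b$, subadditivity gives $\E[\tX^{\theta/2}\one_{N=d}]\le m(\theta)K_\theta$.

On the event $N>d$, Lemma~\ref{lem:frame} with $k=d+1$ bounds the probability that $\tX>t$ by $C\phi(t)^2$. Therefore
\[
 K_\theta\le1+m(\theta)K_\theta+C\int_0^\infty t^{\theta/2-1}\phi(t)^2\dd t .
\]
Because $\theta<1$, Fubini's theorem gives $\int_0^\infty t^{\theta/2-1}\phi(t)\dd t=C_\theta K_\theta$. By tightness, $\phi(t)\le\eps$ for $t\ge L_\eps$, uniformly in $\eta$. The integral in the display is thus at most $C_{\theta,\eps}+\eps C_\theta K_\theta$. As $m(\theta)<1$ and $K_\theta<\infty$, choosing $\eps$ small shows that $K_\theta$ is bounded uniformly in $\eta$.

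Hence $\phi(t)\le C_\theta t^{-\theta/2}$, and Lemma~\ref{lem:frame} gives $\Prob(S>\lambda t)\le C_\theta t^{-\theta}$. Since $S/\lambda\le1/\alpha$, we obtain
\begin{equation}\label{eq:bup}
 s/\lambda\le C_\theta\,\alpha^{\theta-1}.
\end{equation}

\medskip
\paragraph{Step 3: the lower bound.}
Fix $\eps>0$. Call a descending path $x_0,\dots,x_\ell$ from the root of a branch \emph{thin} if each of $x_0,\dots,x_{\ell-1}$ has exactly $d$ children. The numbers of thin paths of lengths $\ell=0,1,\dots$ form a Galton--Watson process with bounded offspring and mean $b<1$. Its $\ell$th generation has mean $b^\ell$ and second moment at most $Cb^\ell$. So a thin path of length $\ell$ exists with probability at least $cb^\ell$.

Condition on this event, and choose such a path using only the shape of the tree down to depth $\ell$. Let $u_0=v_0$, and let $u_i$ be the direction of the edge $x_{i-1}x_i$. Let $h_i$ be a unit vector, with a uniform sign, orthogonal to the directions joining $x_{i-1}$ to its other $d-1$ children. The vectors $u_0,h_1,u_1,\dots,h_\ell,u_\ell$ are independent and uniform. Hence the products $\xi_i=u_{i-1}\cdot h_i$ and $\xi_i'=u_i\cdot h_i$ are independent copies of $\xi$.

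Let $y_i$ be the value of $1/\tZ$ for the branch rooted at $x_i$, in the direction $u_i$. By \eqref{eq:test}, $\xi_i^2y_{i-1}\le\alpha+(\xi_i')^2y_i$. With $\Pi_i=\prod_{j\le i}(\xi_j/\xi_j')^2$, iteration gives
\begin{equation}\label{eq:chain}
 y_0\le\alpha\,\Sigma_\ell+\frac{y_\ell}{\Pi_\ell},\qquad\Sigma_\ell=\sum_{i=1}^\ell\frac1{\xi_i^2\,\Pi_{i-1}} .
\end{equation}
By rotation invariance, $y_\ell$ is a copy of $1/\tZ$ that is independent of the $\xi_i,\xi_i'$. In particular $\Prob(y_\ell\le1)\ge1/2$.

Let $\Prob_*$ be the law under which the pairs $(\xi_i,\xi_i')$ are i.i.d.\ with density $b|\xi_i/\xi'_i|^{\theta_*}$ relative to their original law. This is a probability density because $m(\theta_*)=1$. Under $\Prob_*$, the variables $\log|\xi_i|$ and $\log|\xi_i'|$ are integrable, and $\log\Pi_1$ has mean $\chi=2m'(\theta_*)>0$. By the law of large numbers, $\Sigma_\ell$ converges $\Prob_*$-almost surely. Take $\ell=\lceil(1+\eps)\chi^{-1}\log(1/\alpha)\rceil$. For a large constant $L$ and all small $\alpha$, the event
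\[
 \mathcal E=\{\Sigma_\ell\le L,\ \ \alpha^{-1}\le\Pi_\ell\le\alpha^{-1-2\eps}\}
\]
has $\Prob_*$-probability at least $1/2$. Its original probability is therefore
\[
 \E_*\big[b^{-\ell}\,\Pi_\ell^{-\theta_*/2}\,\one_{\mathcal E}\big]\ge\tfrac12\,b^{-\ell}\alpha^{\theta_*(1/2+\eps)}.
\]
Combining this with \eqref{eq:chain} and with the probability that a thin path exists, we get
\[
 \Prob\big(1/\tZ\le(L+1)\alpha\big)\ge c\,\alpha^{\theta_*(1/2+\eps)}.
\]
When $N_o=d+1$, a test vector orthogonal to $v_3,\dots,v_{d+1}$ shows that $dS/\lambda\ge(\alpha+1/\tZ_1+1/\tZ_2)^{-1}$. By independence,
\begin{equation}\label{eq:blow}
 s/\lambda\ge c\,\alpha^{\theta_*(1+2\eps)-1}.
\end{equation}

\medskip
\paragraph{Step 4: conclusion.}
By \eqref{eq:bup} and \eqref{eq:blow}, $s/\lambda=\alpha^{\theta_*-1+o(1)}$ as $\eta\downarrow0$. In view of \eqref{eq:scale}, this reads $s^2=(\eta/s)^{\theta_*-1}\eta^{o(1)}$, that is, $s(\eta)=\eta^{-\beta+o(1)}$. From \eqref{eq:S} we have
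\[
 \nu_p([0,\omega])\le2\omega s(\omega),\qquad s(\eta)\le\frac{\nu_p([0,\omega])}\eta+\frac{2\eta}\omega s(\omega).
\]
The first inequality is the upper bound in the theorem. In the second, take $\eta=\omega^{1+\eps}$. The last term is then negligible compared with $s(\eta)$, so $\nu_p([0,\omega])\ge\omega^{(1+\eps)(1-\beta)+o(1)}$. Letting $\eps\downarrow0$ completes the proof of Theorem~\ref{thm:buckler}.\qed

\section{From the finite graphs to the tree}\label{sec:limit}

For completeness, we include the standard argument that identifies the limit of $\nu_{G_n}$.

\begin{lemma}\label{lem:limit}
Under the assumptions of the introduction, $\nu_{G_n}\to\nu_p$ weakly in probability.
\end{lemma}

\begin{proof}
In $G_n$ and in the limiting tree, delete every edge with an endpoint of degree larger than $L$. Denote the resulting Hessians by $M_n^L,M^L$ and the corresponding measures by $\nu_{G_n}^L,\nu_p^L$.

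These Hessians have norm at most $2L$, and a diagonal block of their $k$th power is a bounded function of the marked ball of radius $k+1$. Given $G_n$, each block depends on a bounded number of directions, and each direction affects a bounded number of blocks. Chebyshev's inequality and local convergence therefore give convergence in probability of the normalized traces of all powers of $M_n^L$. Hence $\nu^L_{G_n}\to\nu_p^L$ weakly in probability.

Deleting an edge changes the Hessian by a matrix of rank one. The distribution functions of $\nu_{G_n}$ and $\nu^L_{G_n}$ thus differ by at most $\frac1{dn}\sum_x\deg(x)\one_{\deg(x)>L}$. This tends in probability to $\E[N_o\one_{N_o>L}]/d$, which vanishes as $L\to\infty$. Finally, $M^Lu\to Mu$ for finitely supported $u$, and these functions form a core for $M$. So $M^L\to M$ in the strong resolvent sense, and $\nu_p^L\to\nu_p$.
\end{proof}

\end{document}
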